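# Murphy's law for coisotropic submanifolds, foliations and smooth group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a metrizable space occurs as an open subset of a moduli space of coisotropic submanifolds if and only if it is Polish. The formal moduli space of Oh and Park can be prescribed independently, as any complete Noetherian local real algebra with residue field ℝ. In particular, formally unobstructed deformations can be smoothly obstructed, and the space of coisotropic submanifolds need not be locally connected. This answers questions of Oh and Park. Analogous theorems hold for smooth group actions and foliations on closed manifolds. They show that infinitesimal rigidity does not imply local rigidity, which answers a question of Zimmer.

## 1. Introduction

### Previous results

For a closed symplectic manifold $X$, let $\mathcal C(X)$ be the space of closed coisotropic submanifolds, with the $C^\infty$ topology. Give $\mathcal M(X)=\mathcal C(X)/\mathrm{Ham}(X)$ the quotient topology.

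Oh and Park [OP] constructed an $L_\infty$-algebra governing the formal deformations of $Y\in\mathcal C(X)$. The tangent space of their formal moduli space is the leafwise cohomology $H^1(\mathcal F)$ of the null foliation. They asked:

- Is $\mathcal C(X)$ locally path-connected (§3)?
- Is the $L_\infty$-algebra formal (§10)?
- If the formal problem is unobstructed, is the $C^\infty$ problem unobstructed (§11)?

Obstructed examples were found by Zambon [Za], Oh–Park, and Kieserman [Ki]. In these the obstruction is already formal. Ruan [Ru] and Geudens [Ge] proved unobstructedness within restricted classes of deformations. Schätz and Zambon [SZ] identified nearby coisotropic submanifolds with Maurer–Cartan elements, and Hamiltonian equivalence with gauge equivalence. To my knowledge, the first and third questions have remained open.

There is a parallel problem in dynamics. Weil [We] proved that a homomorphism from a finitely generated group $\Gamma$ to a Lie group is locally rigid if $H^1(\Gamma,\mathfrak g)=0$. Zimmer asked whether the vanishing of $H^1(\Gamma,\mathrm{Vect}(B))$ likewise gives local rigidity of an action on a closed manifold $B$; see [Fi]. The general criteria of Fisher [Fi] for actions and of Hamilton for foliations (see [GZ]) require additional tameness hypotheses.

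The universality theorems of Mnëv [Mn], Kapovich–Millson [KM] and Vakil [Va] realize arbitrary algebraic singularities defined over ℤ in various algebraic moduli spaces. We prove a universality theorem in the smooth category.

### Results

Throughout, $P$ is a nonempty Polish space, that is, a separable completely metrizable space. Also $R=\mathbb R[[t_1,\dots,t_d]]/I$, where $I$ is any proper ideal.

**Theorem A.** *For every $P$ and $R$ there are a closed symplectic 38-manifold $X$ and a continuous family $(Y_p)_{p\in P}$ of closed coisotropic submanifolds of codimension 4 such that:*

1. *$p\mapsto[Y_p]$ is a homeomorphism from $P$ onto an open subset of $\mathcal M(X)$;*
2. *the formal moduli space of every $Y_p$ is $\operatorname{Spf}R$.*

**Corollary 1.**

(a) *A metrizable space is homeomorphic to an open subset of some $\mathcal M(X)$ if and only if it is Polish. The space $\mathcal C(X)$ need not be locally connected.*

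(b) *There is a formally unobstructed $Y$ with $H^1(\mathcal F)=\mathbb R$ such that every nearby coisotropic submanifold is Hamiltonian isotopic to $Y$. No nonzero class in $H^1(\mathcal F)$ is tangent to a smooth path of coisotropic submanifolds.*

(c) *There is a continuous path of pairwise inequivalent coisotropic submanifolds, all with $H^1(\mathcal F)=0$.*

(d) *The Oh–Park $L_\infty$-algebra need not be formal.*

**Theorem B.** *There are a finitely presented group $\Gamma$, a closed 19-manifold $B$, an open subset of $\mathrm{Hom}(\Gamma,\mathrm{Diff}B)/\mathrm{Diff}B$, and a continuous map from this subset to the Cantor set, with the following property. For every $P$ and $R$, some fibre is homeomorphic to $P$, and each action in that fibre has formal moduli space $\operatorname{Spf}R$.*

**Theorem C.** *For every $P$ and $R$ there are a closed 23-manifold $Y$, an open subset of the space of 4-dimensional foliations of $Y$ modulo isotopy, and a continuous map from this subset to the Cantor set, with the following property. Some fibre is homeomorphic to $P$, and each foliation in that fibre has formal moduli space $\operatorname{Spf}R$.*

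**Corollary 2.** *There is a smooth action of a finitely presented group on a closed manifold $B$ that has $H^1(\Gamma,\mathrm{Vect}(B))=0$ and is not locally rigid. There is a foliation of a closed manifold that has $H^1(\mathcal F;N\mathcal F)=0$ and is not rigid.*

### Method

Section 2 realizes $(P,R)$ by countably many quadratic equations. Section 3 encodes all such systems in one finite system of functional equations, storing the coefficients in the digits of one real number $\lambda$. Section 4 turns functional equations into group relations, in the spirit of the von Staudt constructions used in [Mn, KM]. Section 5 suspends the resulting actions. In the symplectic case, the cohomology class of the symplectic form fixes $\lambda$.

### Conventions

Manifolds and maps are $C^\infty$, and "close" refers to the $C^\infty$ topology.

The letter $A$ denotes an Artin local ℝ-algebra with residue field ℝ and maximal ideal $\mathfrak m$. Functions and tensors *over $A$* are obtained by tensoring with $A$. A diffeomorphism or embedding over $A$ is $\exp(v)\circ\varphi$, where $\varphi$ is an ordinary one and $v\in\mathrm{Vect}\otimes\mathfrak m$. We call $\exp(v)$ *infinitesimal*.

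Let $\mathrm{Def}(A)$ be the set of deformations over $A$ of a given object, modulo infinitesimal diffeomorphisms. For coisotropic embeddings we divide by infinitesimal Hamiltonian diffeomorphisms and reparametrizations. This is the formal problem of [OP, §11]; see also [LOTV, §4]. The formal moduli space *is $\operatorname{Spf}R$* if $\mathrm{Def}(A)\cong\mathrm{Hom}(R,A)$ naturally in $A$. For $A=\mathbb R[\varepsilon]/(\varepsilon^2)$, the set $\mathrm{Def}(A)$ is the relevant first cohomology group named above.

## 2. Quadratic equations

Let $\mathfrak s$ be the Fréchet space of rapidly decreasing real sequences $(\xi_k)_{k\in\mathbb Z\setminus0}$, and put $\xi_0=1$. A *quadratic system* is a countable family of equations
$$\sum_{k,l\in\mathbb Z}q_{kl}\,\xi_k\xi_l=0,$$
each with rapidly decreasing real coefficients. Solutions over $A$ are taken in $\mathfrak s\otimes A$.

We may index the unknowns by a finite disjoint union of sets $\mathbb N^j$, using a bijection with $\mathbb Z\setminus 0$ that is polynomially bounded in both directions. A complex unknown counts as two real ones.

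**Proposition 2.1.** *For every $P$ and $R$ there is a quadratic system whose space of real solutions is homeomorphic to $P$. Its solutions over $A$ reducing to any given real solution correspond naturally to $\mathrm{Hom}(R,A)$.*

*Proof.* By juxtaposing two systems, it suffices to treat the pairs $(\text{point},R)$ and $(P,\mathbb R)$.

*The pair $(\text{point},R)$.* Let $I$ be generated by finitely many series $\sum_\nu F_{i\nu}t^\nu$. Put $c_\nu=|\nu|!\,\max(1,\max_i|F_{i\nu}|)$. For unknowns $\xi_\nu$, $\nu\in\mathbb N^d$, with $\xi_0=1$, impose
$$\frac{\xi_{\nu+\nu'}}{c_{\nu+\nu'}}=\frac{\xi_\nu}{c_\nu}\,\frac{\xi_{\nu'}}{c_{\nu'}},\qquad \sum_\nu\frac{F_{i\nu}}{c_\nu}\,\xi_\nu=0 .$$
The first equations say that $\xi_\nu=c_\nu t^\nu$ for some $t\in A^d$. This sequence is rapidly decreasing exactly when $t\in\mathfrak m^d$. The remaining equations then say that $t$ defines a homomorphism $R\to A$.

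*The pair $(P,\mathbb R)$.* Embed $P$ as a $G_\delta$ subset of the compact metrizable group $Q=(S^1)^{\mathbb N}$. Write $Q\setminus P=\bigcup_{r\ge1}C_r$ with $C_r$ closed. For $r,k\ge1$ put
$$g_{r,k}(w)=2^{-r}k^{-r}\max\bigl(0,\,1-k\operatorname{dist}(w,C_r)\bigr),$$
with $g_{r,k}=0$ if $C_r$ is empty.

If $w\in C_r$ for some $r$, the array $g(w)$ is not rapidly decreasing. Now let $w\in P$ and fix an exponent $M$. For $r\le M$ and large $k$, the functions $g_{r,k}$ vanish on a fixed neighbourhood of $w$. For $r>M$ we have
$$(r+k)^Mg_{r,k}\le(2r)^M2^{-r}/k,$$
which tends to zero as $r+k\to\infty$. So $g(w)$ is rapidly decreasing exactly when $w\in P$, and $g:P\to\mathfrak s$ is continuous.

Choose real trigonometric polynomials $h_{r,k}$ with $|h_{r,k}-g_{r,k}|\le2^{-r-k}$. The array $h$ has the same two properties.

Enumerate the characters of $Q$ as $\chi_1,\chi_2,\dots$, and consider the arrays
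$$u_k=2^{-k}\chi_k(w),\qquad v_{a,k}=2^{-a-k}w_a^{2^k},\qquad \eta_{r,k}=h_{r,k}(w).$$
They are characterized by a quadratic system: the numbers $2^ku_k$ have modulus one and multiply as the characters do, and each $v_{a,k}$ and $\eta_{r,k}$ is a specified finite linear combination of the $u_k$. The real solutions in $\mathfrak s$ therefore form a copy of $P$.

A solution over $A$ reducing to $w\in P$ is obtained by replacing each $w_a$ by $w_ae^{i\theta_a}$, with $\theta_a\in\mathfrak m$. Suppose $\theta_a\in\mathfrak m^j\setminus\mathfrak m^{j+1}$. Modulo $\mathfrak m^{j+1}$,
$$v_{a,k}=2^{-a}w_a^{2^k}\,(2^{-k}+i\theta_a),$$
which does not tend to zero as $k\to\infty$. Hence every $\theta_a$ vanishes. ∎

## 3. A universal system of functional equations

Put $n=11$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. A *functional system* has finitely many unknowns $f_i\in C^\infty(\mathbb T^n,\mathbb R)$. It consists of finitely many polynomial equations, with rational coefficients, in the functions $\cos x_j$, $\sin x_j$ and $f_i\circ a$ with $a\in GL_n(\mathbb Z)$.

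**Proposition 3.1.** *There is a functional system whose solution space $\mathrm{Sol}$ has the following properties.*

1. *The unknowns $f_0$ and $f_1$ are constant, and $f_0$ takes values in a Cantor set.*
2. *For every quadratic system there is $\lambda\in\mathbb R$ such that $\mathrm{Sol}_\lambda=\{f\in\mathrm{Sol}:f_0=\lambda\}$ is homeomorphic to its space of real solutions.*
3. *Solutions over $A$ reducing to points of $\mathrm{Sol}_\lambda$ correspond naturally to solutions $\xi$ of the quadratic system over $A$. They satisfy $f_0=\lambda$ and $f_1=\xi_1$.*

*Proof.* We allow complex unknowns, by taking real and imaginary parts, and write $z_j=e^{ix_j}$. We also allow functions of fewer variables: $F$ is independent of $x_j$ exactly when it is invariant under a transvection $x_j\mapsto x_j+x_k$.

**Step 1: operations.** Call an operation *definable* if its graph is described by a functional system with auxiliary unknowns, subject to two conditions. Over every $A$, the output and auxiliary unknowns exist and are uniquely determined by the input. Over ℝ, they depend continuously on it.

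The following operations on functions independent of $x_n$ are definable.

- *Restriction.* $h=F|_{z_1=\pm1}$ if and only if $h$ is independent of $x_1$ and $F-h=(z_1\mp1)v$ for some $v$.
- *Differentiation.* $h=\partial F/\partial z_1$ if and only if, for some $v$,
$$F(x_n,x_2,\dots)-F(x_1,x_2,\dots)-(z_n-z_1)h=(z_n-z_1)^2v .$$
- *Averaging.* $h$ is the average of $F$ over $x_1$ if and only if $h$ is independent of $x_1$ and $F-h=z_1\,\partial u/\partial z_1$ for some $u$ with $u|_{z_1=1}=0$.

Over ℝ these statements follow from Taylor's formula with integral remainder and the fundamental theorem of calculus. They are linear, so they also hold over $A$.

Consequently each Fourier coefficient $\hat F(k)$ is definable. So is the convolution $F*F'$ of functions on $\mathbb T^5$, which is the average of $F(x-y)F'(y)$ over $y$. Convolution multiplies Fourier coefficients termwise, and multiplication by $z_j^{\pm1}$ shifts them.

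**Step 2: weights.** Let $p$ be an integer polynomial on $\mathbb Z^5$ such that $2^{-p}$ is rapidly decreasing. We claim that the function $W$ with $\hat W=2^{-p}$ is the unique solution of a functional system, over every $A$.

Take $r>\deg p$. Prescribe $\hat W$ on $\{0,\dots,r-1\}^5$, and impose, for $j=1,\dots,5$,
$$\prod_{b\text{ even}}\hat W(k+be_j)^{\binom rb}=\prod_{b\text{ odd}}\hat W(k+be_j)^{\binom rb}\qquad(k\in\mathbb Z^5),$$
where $0\le b\le r$. These are five convolution equations. They hold for $2^{-p}$ because the $r$th differences of $p$ vanish. The factors with $b=0$ and $b=r$ have exponent one, so $r$ consecutive invertible values on a line determine the next and the previous value. This proves uniqueness.

**Step 3: digits.** The map $k\mapsto2k^2+k$ is an injection $\mathbb Z\to\mathbb N$, and $(a,b)\mapsto(a+b)^2+a$ is injective on $\mathbb N^2$. Composing these maps gives an injective integer polynomial $\kappa:\mathbb Z^5\to\mathbb N$ with $\kappa(k)\ge\sum|k_j|$. By Step 2 we may use the functions $W,W'$ with
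$$\hat W(k)=4^{-\kappa(k)},\qquad \hat W'(k)=2^{k_4}4^{-\kappa(k)}.$$

Introduce an unknown $E$ on $\mathbb T^5$, put $D=E*W'$, and impose $D*D=D*W$. The only idempotents of $\mathbb C\otimes A$ are 0 and 1. So over every $A$ this equation says that
$$\hat E(k)=d_k2^{-k_4},\qquad d_k\in\{0,1\}.$$
Define
$$f_0=D(0)=\sum_kd_k4^{-\kappa(k)},\qquad K=E|_{z_4=1,\ z_5=-1}.$$
The number $f_0$ lies in a Cantor set. Its base 4 digits determine $E$, and hence $K$. For $k\in\mathbb Z^3$,
$$\hat K(k)=\sum_{j,l}(-1)^l\,d_{(k,j,l)}\,2^{-j}.$$

Every rapidly decreasing real array $\hat K$ arises in this way. Use the binary digits of $|\hat K(k)|$, placed at $l=0$ or $l=1$ according to the sign. The resulting $\hat E(k,j,l)$ is at most $\min(|\hat K(k)|,2^{-j})$ and vanishes for $j\ll0$, so it is rapidly decreasing.

**Step 4: the equations.** Introduce an unknown $\xi$ on $\mathbb T$ with $\overline{\xi(x)}=\xi(-x)$ and $\hat\xi(0)=1$. Put $f_1=\hat\xi(1)$. Require the average of $K(x_1,x_2,x_3)\,\xi(-x_2)\,\xi(-x_3)$ over $x_2,x_3$ to vanish. This says that
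$$\sum_{k,l}\hat K(i,k,l)\,\hat\xi(k)\hat\xi(l)=0\qquad(i\in\mathbb Z).$$
Every quadratic system takes this form once its equations are multiplied by sufficiently small positive constants. Choose $E$ giving this $K$, and let $\lambda$ be the corresponding value of $f_0$. All unknowns are determined, continuously, by $(E,\xi)$, and $E$ has no nontrivial deformation over any $A$. The proposition follows. ∎

**Lemma 3.2.** *After adding uniquely and continuously determined unknowns, $\mathrm{Sol}$ is an open subset of the solution space of a finite system of equations of the forms*
$$f_i=f_j\circ a,\qquad f_k=f_if_j,\qquad 7f_i+24f_j+25f_k=0,\qquad f_k\cos x_l=f_j\sin x_l.\tag{1}$$
*The solutions over $A$ reducing to points of $\mathrm{Sol}$ are unchanged.*

*Proof.* The third form with $i=j=k$ defines 0. The equation $h=f+g$ is expressed by $7u+25f=0$, $24v+25g=0$ and $7u+24v+25h=0$. The equation $e=e^2$ has only the solutions 0 and 1. The equations $u^2+v^2=1$ and $v\cos x_l=u\sin x_l$ have only the solutions $\pm(\cos x_l,\sin x_l)$. All of this holds over every $A$.

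Restrict to the open subset where $e=1$ and all the signs are positive. Every polynomial equation can now be built from sums and products. ∎

From now on $f=(f_0,\dots,f_m)$ lists the unknowns of the system (1).

## 4. From equations to group actions

### 4.1 The manifold and its symmetries

Let $G=PU(5)$ act on $\mathbb{CP}^4$. Let $Z_k(\theta)\in G$ multiply the $k$th coordinate by $e^{i\theta}$. Normalize the Fubini–Study form and its equivariant moment map $\mu$ so that $\iota_v\,\omega_{FS}=d\langle\mu,v\rangle$ for $v\in\mathfrak g$, and so that $Z_k$ has Hamiltonian
$$\mu_k(u)=|u_k|^2/|u|^2-1/5.$$
Let $H\cong U(4)$ be the stabilizer of $e=[1:0:0:0:0]$.

Let $\Lambda=SU(5,\mathbb Z[i,1/10])\subset G$. This $S$-arithmetic group is a lattice in $SU_5(\mathbb Q_2(i)/\mathbb Q_2)\times SL_5(\mathbb Q_5)$, whose factors have ranks 2 and 4. It therefore has property (T) [Ma, Chapters I and III], and it is finitely presented [PR, Chapter 5].

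The number $\zeta=(3+4i)/5$ is not a root of unity. So $\operatorname{diag}(\zeta,\bar\zeta)$ and the real rotation with cosine $3/5$ generate a dense subgroup of $SU(2)$. Placing them in $2\times2$ blocks shows that $\Lambda$ is dense in $G$.

Define $\alpha$ by $e^{i\alpha}=\zeta^5$. Then $r=Z_1(\alpha)$ lies in $\Lambda$, being the class of $\operatorname{diag}(\zeta^4,\bar\zeta,\dots,\bar\zeta)$. Together with the blocks in the last four coordinates, $r$ generates a finitely generated subgroup $\Lambda_H$ that is dense in $H$. Let $w\in\Lambda$ be the cyclic permutation of the five coordinates.

We treat two cases at once. In both, $B=T\times\mathbb{CP}^4$, where $T$ is a torus with angular coordinates $\phi_j$.

- **Smooth case.** $T=\mathbb T^n$, $\phi=x$, and $\mathcal G=\mathrm{Diff}(B)$. Let $\sigma$ be complex conjugation of $\mathbb{CP}^4$, and put $\Lambda'=\Lambda\rtimes\langle\sigma\rangle$.
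- **Symplectic case.** $T=\mathbb T^{2n}$, $\phi=(x,y)$, and $\mathcal G=\mathrm{Symp}(B,\omega_B)$, where $\omega_B=\sum dx_j\wedge dy_j+\omega_{FS}$. Put $\Lambda'=\Lambda$.

In formulas, omit $y$ in the smooth case. The group $GL_n(\mathbb Z)$ acts by $a(x,y,u)=(ax,a^{-\top}y,u)$. For $g:\mathbb T^n\to G$ define
$$\hat g(x,y,u)=\bigl(x,\ y-\langle\mu(u),g^{-1}dg\rangle,\ g(x)u\bigr).$$
By equivariance of $\mu$, the map $g\mapsto\hat g$ is an injective homomorphism. Also $a^{-1}\hat ga=\widehat{g\circ a}$. In the symplectic case $\hat g$ preserves $\omega_B$, by the minimal coupling identity: the pullback of $\omega_{FS}$ under $(x,u)\mapsto g(x)u$ is $\omega_{FS}-d\langle\mu,g^{-1}dg\rangle$.

For $\theta:\mathbb T^n\to\mathbb T$ put
$$S(\theta)=\widehat{Z_1(\theta)}:\ (x,y,u)\mapsto\bigl(x,\ y-\mu_1(u)\,d\theta,\ Z_1(\theta(x))u\bigr).$$
Since $Z_1(\theta)\cdots Z_5(\theta)=1$ in $G$, we have $(S(\theta)w)^5=1$.

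Put $L_j=S(x_j)$. In the symplectic case also put $L_{n+j}=J^{-1}L_jJ$, where $J(x,y,u)=(y,-x,u)$. Thus each $L_j$ acts on $\mathbb{CP}^4$ by $Z_1(\phi_j)$.

The group $H$ fixes only the point $e$, and it acts on the affine chart $\mathbb C^4$ centred at $e$ by the standard representation. This has two consequences.

**(C1)** A diffeomorphism commuting with $G$ has the form $\varphi\times\mathrm{id}$.

**(C2)** A diffeomorphism $g$ commuting with $H$ preserves $T\times\{e\}$, and it acts on the normal bundle by complex scalars. Let $\vartheta(g):T\to\mathbb T$ be minus their argument. Then
$$\vartheta(gg')=\vartheta(g)\circ g'|_{T\times\{e\}}+\vartheta(g'),\qquad\vartheta(S(\theta))=\theta,\qquad\vartheta(L_j)=\phi_j,\qquad\vartheta(\varphi\times\mathrm{id})=0 .$$

The next lemma recognizes the maps $S(\theta)$ by group relations.

**Lemma 4.1.** *Let $g\in\mathcal G$ be sufficiently close to a given $S(\theta_0)$. Suppose that $g$ commutes with $H$ and that $(gw)^5=1$. In the smooth case assume $(\sigma g)^2=1$. In the symplectic case assume that $g$ commutes with all translations of $y$. Then $\vartheta(g)$ depends only on $x$, and $g=S(\vartheta(g))$.*

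*Proof.* Work on the dense open set where $-1/5<\mu_1<4/5$. It is the union of the principal $H$-orbits, so $g$ preserves it. We first show that $g$ preserves the functions $x$ and $\mu_1$.

In the smooth case, $g$ induces a diffeomorphism $\bar g$ of the orbit space $\mathbb T^n\times(-1/5,4/5)$. Since $\sigma$ acts trivially there, $\bar g^2=1$. On a coordinate ball, $\bar g$ is $C^1$-close to the identity, so it cannot interchange two distinct points. It is thus the identity on a smaller ball. An involution preserves a Riemannian metric, so $\bar g$ is the identity everywhere.

In the symplectic case, $g$ preserves the Hamiltonian vector fields of $\mu_1$ and of the $x_j$. So it changes these functions by constants. The constant for $\mu_1$ is zero because $g$ preserves volume. The constant $b$ for $x$ is small, and $(gw)^5=1$ gives $5b=0$ in $\mathbb T^n$. Hence $b=0$.

The $U(4)$-equivariant self-maps of $S^7$ are the unit scalars. Therefore
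$$g(x,y,u)=\bigl(x,\ y+\eta(x,\mu_1),\ Z_1(\theta(x,\mu_1))u\bigr)$$
for some smooth $\eta$ and $\theta$. The relation $(gw)^5=1$ says that the product of the five conjugates $w^kgw^{-k}$ is trivial. At points with all $u_k\ne0$, this gives
$$\theta(x,\mu_1)=\dots=\theta(x,\mu_5).$$
Thus $\theta(x,a)=\theta(x,b)$ whenever $a+b<3/5$. Taking $b$ near $-1/5$ shows that $\theta$ depends only on $x$. This finishes the smooth case.

In the symplectic case, $S(\theta)^{-1}g$ is a small shift $y\mapsto y+\eta'(x,\mu_1)$. It is symplectic, so $\sum dx_j\wedge d\eta'_j=0$. Hence $\eta'$ is independent of $\mu_1$. The relation now gives $5\eta'=0$ in $\mathbb T^n$, so $\eta'=0$. ∎

### 4.2 The group

Form the free product of $\Lambda'$, $GL_n(\mathbb Z)$, and the free group on letters $t_j,\ell_j$ ($1\le j\le\dim T$), $\tau$, and $s_0,\dots,s_m$. Let $\Gamma_0$ be its quotient by the following relations.

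- **(R1)** The $t_j$, $\tau$ and $GL_n(\mathbb Z)$ commute with $\Lambda$. The element $\tau$ commutes with the $t_j$. Conjugation by $-I\in GL_n(\mathbb Z)$ inverts $\tau$ and the $t_j$.
- **(R2)** Each $g\in\{\ell_j,s_i\}$ commutes with $\Lambda_H$ and satisfies $(gw)^5=1$. In the smooth case, $(\sigma g)^2=1$. In the symplectic case, each $s_i$ commutes with $t_{n+1},\dots,t_{2n}$.
- **(R3)** $\ell_jt_k=r^{\delta_{jk}}t_k\ell_j$ and $\ell_j\tau=s_0^{\delta_{j1}}\tau\ell_j$.
- **(R4)** For each $a$ in a finite generating set of $GL_n(\mathbb Z)$, we have $a^{-1}\ell_ja=\prod_k\ell_k^{a_{jk}}$. Here $(a_{jk})$ is the matrix by which $a$ acts on $T$.

The group $\Gamma_0$ is finitely presented.

Let $f=(f_0,\dots,f_m)$ be any tuple of real smooth functions on $\mathbb T^n$ with $f_0$ constant. Define $\rho_f:\Gamma_0\to\mathcal G$ as follows. The groups $\Lambda'$ and $GL_n(\mathbb Z)$ act as above. The element $t_j$ translates $\phi_j$ by $\alpha$, and $\tau$ translates $x_1$ by $\arctan f_0$. Finally,
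$$\rho_f(\ell_j)=L_j,\qquad\rho_f(s_i)=S(\arctan f_i).$$
The relations follow directly from the formulas of §4.1.

We use the following theorem of Fisher and Margulis [FM, Theorem 1.1].

> Let a discrete group with property (T) act by isometries on a closed Riemannian manifold. For every $C^\infty$-neighbourhood of the identity diffeomorphism, every sufficiently $C^\infty$-close action is conjugate to the given one by a diffeomorphism in that neighbourhood.

**Proposition 4.2.**

(a) *Every $\rho:\Gamma_0\to\mathcal G$ close to $\rho_f$ equals $h\rho_{f'}h^{-1}$ for some $f'$ and some $h\in\mathcal G$. Moreover $h\to\mathrm{id}$ and $f'\to f$ as $\rho\to\rho_f$.*

(b) *The same holds for deformations of $\rho_f$ in $\mathcal G$ over $A$, with $h$ infinitesimal and $f'$ reducing to $f$.*

(c) *If a diffeomorphism of $B$ conjugates $\rho_f$ to $\rho_{f'}$, then $f=f'$. The same holds over $A$.*

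*Proof of (a).* We normalize the generators in four steps.

*Step 1: the group $\Lambda'$.* By the Fisher–Margulis theorem, we may conjugate so that $\Lambda'$ acts in the standard way. In the symplectic case, this conjugation carries $\omega_B$ to a nearby cohomologous form, which is $G$-invariant by density. The equivariant Moser argument then corrects the conjugating map to a symplectic one.

*Step 2: the translations.* By (R1) and (C1), $\rho(t_k)=\varphi_k\times\mathrm{id}$. By (R2) and (C2), the map
$$\Theta=\bigl(\vartheta(\rho(\ell_j))\bigr)_j:T\to T$$
is defined. It is close to the identity, so it is a diffeomorphism. Applying $\vartheta$ to (R3) gives
$$\Theta\circ\varphi_k=\Theta+\alpha e_k .$$
Conjugate by $\Theta\times\mathrm{id}$. Now the $t_k$ act in the standard way, and $\vartheta(\rho(\ell_j))=\phi_j$.

The $t_k$ generate a dense group of translations. In the symplectic case, the form $\Theta_*\sum dx_j\wedge dy_j$ is therefore translation invariant. It is also cohomologous to $\sum dx_j\wedge dy_j$, so the two are equal. Thus this conjugation is symplectic too.

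*Step 3: the $\ell_j$ and $s_i$.* By (R2), (R3) and density, Lemma 4.1 applies to every $\rho(s_i)$, and to $\rho(\ell_j)$ for $j\le n$. For $j>n$ it applies to $J\rho(\ell_j)J^{-1}$. So $\rho(\ell_j)=L_j$, and $\rho(s_i)=S(\arctan f_i')$ with $f_i'$ close to $f_i$.

*Step 4: the remaining generators.* For a generator $a$ of $GL_n(\mathbb Z)$, (C1) gives $\rho(a)=\varphi\times\mathrm{id}$. Applying $\vartheta$ to (R4) gives $\phi_j\circ\varphi=\sum_ka_{jk}\phi_k$, so $a$ acts in the standard way.

The map $\rho(\tau)$ commutes with $G$ and with all translations, so it is a translation by some $b\in T$. Applying $\vartheta$ to (R3) gives $b_j=\delta_{j1}\arctan f_0'$. Hence $f_0'$ is constant and $\rho=\rho_{f'}$.

*Proof of (b).* First let $A=\mathbb R[\varepsilon]/(\varepsilon^2)$. Step 1 becomes the vanishing of $H^1(\Lambda',\operatorname{Lie}\mathcal G)$, which has the following standard proof (compare [LZ]).

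By property (T), a cocycle is the coboundary of a vector field in each Sobolev space. This field is unique if its average over the compact closure of $\Lambda'$ is zero. So it is the same field in all Sobolev spaces, and it is smooth. If the cocycle is symplectic, the Lie derivative of $\omega_B$ along this field is invariant and has average zero. It therefore vanishes.

Steps 2–4 and Lemma 4.1 now apply with "close" meaning "equal modulo $\varepsilon$". Their geometric inputs take the following first-order forms.

- An $H$-invariant vector field is tangent to $T\times\{e\}$, and its normal derivative is a complex scalar. This gives (C1) and (C2).
- An involution $\exp(\varepsilon v)$ has $v=0$.
- An invariant vector field tangent to the orbits in Lemma 4.1 is a combination of the $\partial/\partial y_j$ and the generator of $Z_1$, with coefficients depending only on $(x,\mu_1)$.

Thus every cocycle at $\rho_f$ is a coboundary plus a directional derivative of $f\mapsto\rho_f$.

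For general $A$, induct on $\dim A$. Choose a one-dimensional ideal $\mathfrak j$ with $\mathfrak m\mathfrak j=0$. After a conjugation, $\rho\equiv\rho_{f'}\pmod{\mathfrak j}$ for some tuple $f'$ over $A$. Both $\rho$ and $\rho_{f'}$ are actions of $\Gamma_0$, so they differ by a cocycle with coefficients in $\mathfrak j$. The first-order case absorbs this cocycle into $h$ and $f'$.

*Proof of (c).* A conjugating map commutes with $G$, so it is $\varphi\times\mathrm{id}$. It also commutes with each $L_j$, so $\phi_j\circ\varphi=\phi_j$. It is therefore the identity. The argument works over $A$, because the logarithm of a $G$-equivariant infinitesimal diffeomorphism is $G$-invariant. ∎

### 4.3 Imposing the equations

Identify the upper left $SU(2)\subset G$ with the unit quaternions by
$$\mathbf i=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad\mathbf j=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\mathbf k=\mathbf{ij}.$$
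Then $S(\theta)\,\mathbf j\,S(\theta)^{-1}\mathbf j^{-1}=\widehat{e^{\mathbf i\theta}}$.

The elements $(1+\mathbf i+\mathbf j+\mathbf k)/2$ and $(3+4\mathbf k)/5$ lie in $\Lambda$. Conjugating by them replaces the axis $\mathbf i$ by $\mathbf j$, $\mathbf k$ or $\mathbf m=(-7\mathbf i+24\mathbf j)/25$. So for each of these four axes $\mathbf v$, fixed words of $\Gamma_0$ are sent by $\rho_f$ to the normalizations of $1\pm f_i\mathbf v$, and of $f_i+\mathbf v=\mathbf v(1-f_i\mathbf v)$. Using $\ell_l$, we also obtain $\cos x_l+\mathbf i\sin x_l$.

Direct multiplication gives
$$\operatorname{Re}\bigl[(p+q\mathbf i)(1+b\mathbf j)(1-c\mathbf k)\mathbf k\bigr]=pc-qb,$$
$$\operatorname{Re}\bigl[(a+\mathbf i)(b+\mathbf j)(c+\mathbf m)\mathbf k\bigr]=-(7a+24b+25c)/25 .$$
A unit quaternion $g$ satisfies $g^2+1=2\operatorname{Re}(g)\,g$. So over every $A$, we have $\operatorname{Re}g=0$ if and only if $g^2=-1$. Here $-1=\mathbf i^2$ is an element of $\Lambda$.

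In the first identity, take $(p,q)=(1,f_i)$ or $(\cos x_l,\sin x_l)$. Together with the second identity, this turns each of the last three forms in (1) into one group relation. The first form in (1) is the relation $s_i=a^{-1}s_ja$.

Let $\Gamma$ be the quotient of $\Gamma_0$ by the relations corresponding to our system. It is finitely presented, and over every $A$:
$$\rho_f\text{ factors through }\Gamma\iff f\text{ solves the system (1).}\tag{2}$$

**Proof of Theorem B.** Use the smooth case. The map $f\mapsto[\rho_f]$ from $\mathrm{Sol}$ to $\mathrm{Hom}(\Gamma,\mathrm{Diff}B)/\mathrm{Diff}B$ is continuous. It is injective by Proposition 4.2(c). It is open by Proposition 4.2(a), Lemma 3.2 and (2).

By Proposition 4.2(b),(c) and (2), the set $\mathrm{Def}_{\rho_f}(A)$ is the set of solutions over $A$ reducing to $f$. Take $f_0$ as the map to the Cantor set, and apply Propositions 2.1 and 3.1. ∎

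## 5. Foliations and coisotropic submanifolds

### 5.1 Reduction to a local statement

Let $P^+=(P\times\mathbb N)\sqcup\{\infty\}$, where the sets $\{\infty\}\cup(P\times[k,\infty))$ form a neighbourhood basis at $\infty$. This space is Polish. Every neighbourhood of $\infty$ contains an open and closed copy of $P$.

Choose $\lambda$ for the pair $(P^+,R)$, and let $f^*\in\mathrm{Sol}_\lambda$ correspond to $\infty$. It suffices to work in an arbitrarily small neighbourhood of $f^*$.

Every finitely presented group is the fundamental group of a closed symplectic 4-manifold [Go]. Choose such a manifold $(N,\omega_N)$ with $\pi_1N=\Gamma$. For an action $\rho$, let $Y(\rho)=(\tilde N\times B)/\Gamma$ be its suspension, foliated by the images of the slices $\tilde N\times\{b\}$.

Put $\rho^*=\rho_{f^*}$ and $Y=Y(\rho^*)$. Let $\mathrm{pr}:Y\to N$ be the projection, and identify $B$ with the fibre over a base point $q_0\in\tilde N$. Call a foliation of $Y$ *horizontal* if it is complementary to the fibres. It has a holonomy action of $\Gamma$ on $B$, which depends continuously on the foliation.

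The lemmas of this section also hold over $A$, with "close" meaning "equal modulo $\mathfrak m$". The proofs are the same: smooth maps extend over $A$ by Taylor's formula, and flows and parallel transport along nilpotent vector fields are finite sums of iterated integrals.

### 5.2 Suspensions

**Lemma 5.1.**

(a) *For $\rho$ close to $\rho^*$ there is a bundle isomorphism $\Phi_\rho:Y(\rho)\to Y$ that is the identity on $B$. It depends continuously on $\rho$, and $\Phi_{\rho^*}=\mathrm{id}$.*

(b) *A conjugacy $h$ between the holonomies of two horizontal foliations extends to a diffeomorphism of $Y$ carrying one to the other. The extension is close to the identity if $h$ is, provided both foliations are close to a given horizontal foliation.*

(c) *If a diffeomorphism homotopic to the identity carries one horizontal foliation to another, their holonomies are conjugate.*

*Proof.* (a) Choose a nonnegative $\chi\in C_c^\infty(\tilde N)$ with $\chi(q_0)=1$ and $\sum_\gamma\chi(\gamma^{-1}q)=1$. Choose a fibrewise Riemannian metric on $Y$. Send $(q,b)$ to the Riemannian centre of mass, in the fibre over $q$, of the points $\rho^*(\gamma)\rho(\gamma)^{-1}b$ with weights $\chi(\gamma^{-1}q)$.

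This formula intertwines the two $\Gamma$-actions on $\tilde N\times B$. Over a compact fundamental domain only finitely many $\gamma$ contribute, so there it is well defined and close to the identity.

(b) Extend $h$ by parallel transport along the two foliations.

(c) Lift the diffeomorphism to a $\Gamma$-equivariant diffeomorphism of $\tilde N\times B$. Both lifted foliations have leaf space $B$, and the induced map of leaf spaces is a conjugacy. ∎

For $f\in\mathrm{Sol}$ near $f^*$, let $\mathcal F_f$ be the foliation of $Y$ obtained from $\rho_f$ by (a).

**Proof of Theorem C.** Use the smooth case. By Lemma 5.1 and Proposition 4.2, the map $f\mapsto[\mathcal F_f]$ is continuous, injective and open on a neighbourhood $U$ of $f^*$ in $\mathrm{Sol}$. Lemma 5.1 over $A$ gives $\mathrm{Def}_{\mathcal F_f}=\mathrm{Def}_{\rho_f}$.

Choose a copy of $P$ in $U$ that is open and closed in $\mathrm{Sol}_\lambda$. The image of $U\setminus(\mathrm{Sol}_\lambda\setminus P)$, with the map $f_0$, has the required properties. ∎

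### 5.3 The symplectic manifold

From now on we use the symplectic case.

We have $H^1(\Gamma;\mathbb R)=0$. Indeed, $\Lambda$ and $GL_n(\mathbb Z)$ have finite abelianizations, the $t_j$ and $\tau$ are conjugate to their inverses, and the other generators satisfy $(gw)^5=1$. Also $-I$ acts by $-1$ on $H^1(B;\mathbb R)$. Hence $H^1(Y;\mathbb R)=0$.

The form $\omega_B$ induces a closed 2-form $\omega_f$ on $Y$ with kernel $T\mathcal F_f$. It is the only such form that restricts to $\omega_B$ on $B$. Define
$$X=Y\times N,\qquad\Omega=(\omega_{f^*}+\mathrm{pr}^*\omega_N)\oplus(-\omega_N).$$
This is a closed symplectic 38-manifold with $H^1(X;\mathbb R)=0$. The embedding $\iota=(\mathrm{id},\mathrm{pr}):Y\to X$ satisfies $\iota^*\Omega=\omega_{f^*}$. The kernel of this form has rank 4, equal to the codimension, so $\iota$ is coisotropic.

**Lemma 5.2.** *For $f\in\mathrm{Sol}$ close to $f^*$, we have $[\omega_f]=[\omega_{f^*}]$ in $H^2(Y;\mathbb R)$ if and only if $f_0=f_0^*$.*

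*Proof.* The form $\delta=\omega_f-\omega_{f^*}$ vanishes on the fibre $B$. In the Serre spectral sequence, its class therefore has a component in $H^1(\Gamma;H^1(B;\mathbb R))$. This component is represented by the cocycle
$$c(\gamma)(C)=\int_{[q_0,\gamma q_0]\times C}\delta,$$
where $C$ is a loop in $B$.

For a generator $\gamma$, this is the symplectic area swept out by $C$ under a small isotopy from the identity to $\rho_f(\gamma)\rho^*(\gamma)^{-1}$. So $c(\gamma)$ is the flux of that map.

For $\gamma=s_i$ the map is $S(\theta)$, with $\theta$ small and real-valued. It is generated by the Hamiltonian $\theta\mu_1$, so $c(s_i)=0$. For $\gamma=\tau$ it is the translation by $\arctan f_0-\arctan f_0^*$. For all other generators it is the identity.

If $[\delta]=0$, then $c$ is a coboundary. Since $\tau$ acts trivially on $H^1(B;\mathbb R)$, we get $c(\tau)=0$, and hence $f_0=f_0^*$.

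Conversely, suppose $f_0=f_0^*$. Then $c=0$, so $[\delta]=\mathrm{pr}^*\beta$ for some $\beta\in H^2(N;\mathbb R)$. Put $2k=\dim B$. Both $\omega_f^{k+1}$ and $\omega_{f^*}^{k+1}$ vanish. Integrating the difference of their classes over the fibre gives
$$(k+1)\Bigl(\int_B\omega_B^k\Bigr)\beta=0.$$
So $\beta=0$. ∎

**Lemma 5.3.** *Let $j:Y\to X$ be any coisotropic embedding.*

(a) *Every closed form $\omega'$ that is close and cohomologous to $j^*\Omega$ equals $j'^*\Omega$ for an embedding $j'$. We can choose $j'$ continuously in $\omega'$, with $j'=j$ when $\omega'=j^*\Omega$.*

(b) *If coisotropic embeddings $j_0,j_1$ close to $j$ satisfy $j_0^*\Omega=j_1^*\Omega$, their images are Hamiltonian isotopic.*

*Proof.* (a) Using Hodge theory and an extension operator, write $\omega'-j^*\Omega=j^*d\beta$, with $\beta$ depending continuously and linearly on the left side. Moser's argument gives a diffeomorphism $\varphi$ with $\varphi^*\Omega=\Omega+d\beta$. Put $j'=\varphi j$.

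(b) Write $j_s=\varphi_sj$ with $\varphi_s$ close to the identity, and put $\Omega_s=\varphi_s^*\Omega$ for $s=0,1$. Then $\Omega_1-\Omega_0=d\beta$, where $\beta$ is small and $j^*\beta$ is closed. Since $H^1(Y;\mathbb R)=0$, we may subtract a small exact form and assume that $j^*\beta=0$.

The forms $\Omega_s=\Omega_0+s\,d\beta$, $0\le s\le1$, all have the same pullback to $Y$. So $j(Y)$ is coisotropic for each of them. Along $j(Y)$, the Moser vector field is $\Omega_s$-orthogonal to $j(Y)$, and hence tangent to it. Its time-one map $\psi$ therefore preserves $j(Y)$.

Thus $\varphi_1\psi\varphi_0^{-1}$ is a symplectomorphism close to the identity that carries $j_0(Y)$ to $j_1(Y)$. It is Hamiltonian because $H^1(X;\mathbb R)=0$. ∎

**Proof of Theorem A.** Let $U$ be a small open neighbourhood of $f^*$ in $\mathrm{Sol}_\lambda$. Lemmas 5.2 and 5.3(a) give a continuous family of embeddings $\iota_f$, $f\in U$, with $\iota_f^*\Omega=\omega_f$. Their images $Y_f$ are coisotropic. We show that $f\mapsto[Y_f]$ is an open embedding, and then compute the formal moduli spaces.

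*Injectivity.* A Hamiltonian diffeomorphism carrying $Y_f$ to $Y_{f'}$ induces a diffeomorphism of $Y$ carrying $\mathcal F_f$ to $\mathcal F_{f'}$. The retraction $X\to Y$ shows that this diffeomorphism is homotopic to the identity. Lemma 5.1(c) and Proposition 4.2(c) give $f=f'$.

*Openness.* Fix $f\in U$, and let $j$ be a coisotropic embedding close to $\iota_f$. The kernel of $j^*\Omega$ is a horizontal foliation close to $\mathcal F_f$. Its holonomy preserves the restriction of $j^*\Omega$ to $B$, which is close and cohomologous to $\omega_B$.

Apply Moser's argument on $B$, then Proposition 4.2(a) and (2). We obtain $f'\in\mathrm{Sol}$ close to $f$, and a diffeomorphism of $B$ close to the identity that identifies this holonomy and form with $\rho_{f'}$ and $\omega_B$. By Lemma 5.1(b), after a reparametrization close to the identity,
$$j^*\Omega=\omega_{f'}.\tag{3}$$
Since $j$ is homotopic to $\iota$, Lemma 5.2 gives $f_0'=\lambda$. So $f'\in U$. By Lemma 5.3(b), $j(Y)$ is Hamiltonian isotopic to $Y_{f'}$. As $j\to\iota_f$ we have $f'\to f$, which proves openness.

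*Formal moduli.* Fix $f\in U$. Since $(Y,\omega_f)$ is the suspension of $\rho_f$, the preceding lemmas apply with $f$ as base point.

Let $j$ be a coisotropic deformation of $\iota_f$ over $A$. The argument just given, now using Proposition 4.2(b), yields (3) for a solution $f'$ over $A$ that reduces to $f$. By Lemma 5.1(c) and Proposition 4.2(c), $f'$ is unique and depends only on the class of $j$. This defines a natural map from $\mathrm{Def}_{Y_f}(A)$ to the set of solutions over $A$ reducing to $f$.

The map is injective by Lemma 5.3(b). Every such solution has $f_0'=\lambda$ by Proposition 3.1, so the map is surjective by Lemmas 5.2 and 5.3(a). Propositions 2.1 and 3.1 identify its target with $\mathrm{Hom}(R,A)$.

Restricting to an open copy of $P$ in $U$ completes the proof. ∎

## 6. Proofs of the corollaries

**Corollary 1(a).** Theorem A realizes every nonempty Polish space.

Conversely, $\mathcal C(X)$ is second countable. It is locally Polish, because coisotropy is a closed condition on sections of a normal bundle. The quotient map to $\mathcal M(X)$ is open. So every open subset of $\mathcal M(X)$ is a continuous open image of a Polish space. If it is metrizable, it is Polish by Sierpiński's theorem [Ke, §8].

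Local connectedness passes to continuous open images. Taking $P$ to be a Cantor set therefore gives a space $\mathcal C(X)$ that is not locally connected.

**Corollary 1(b).** Take $P$ to be a point and $R=\mathbb R[[t]]$. Number the unknowns of Proposition 2.1 so that $\xi_1=t$. Then $\mathrm{Sol}_\lambda$ is a single point $f^*$, with $f_1^*=0$. Carry out Section 5 at this point, without passing to $P^+$.

We obtain $\mathrm{Def}_Y(A)=\mathfrak m$, with coordinate $f_1$. So $H^1(\mathcal F)=\mathbb R$, and the formal problem is unobstructed. Every nearby coisotropic submanifold is Hamiltonian isotopic to $Y$. Its holonomy is conjugate to $\rho^*$ by a diffeomorphism close to the identity.

It remains to treat smooth paths. Put $\gamma=(-I)\,r\,s_1\in\Gamma$. Since $f_1$ is constant,
$$\rho_f(\gamma)(\phi,u)=\bigl(-\phi,\ Z_1(\alpha+\arctan f_1)u\bigr).$$
The fixed point $(0,e)$ of $\rho^*(\gamma)$ is nondegenerate, so it continues smoothly under perturbation. Let $\operatorname{tr}(\rho)$ be the trace of the derivative of $\rho(\gamma)$ at the continued fixed point. This function is smooth along smooth paths of actions, and it is invariant under small conjugations. Moreover
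$$\operatorname{tr}(\rho_f)=-2n+8\cos(\alpha+\arctan f_1).$$

Consider a smooth path of coisotropic submanifolds through $Y$, with first-order class $c\in H^1(\mathcal F)=\mathbb R$. The function $\operatorname{tr}$ is constant on its holonomies for small times. To first order, those holonomies are conjugate to $\rho_f$ with $f_1=c\varepsilon$. So the derivative of $\operatorname{tr}$ is $-8c\sin\alpha$. Hence $c=0$.

**Corollary 1(c).** Take $P=[0,1]$ and $R=\mathbb R$.

**Corollary 1(d).** Take $R=\mathbb R[t]/(t^3)$. A nonzero first-order deformation then extends to second order but not to third order. In a formal $L_\infty$-algebra, a first-order solution of the Maurer–Cartan equation that extends to second order extends to all orders.

**Corollary 2.** Take $P=[0,1]$ and $R=\mathbb R$ in Theorems B and C. Their proofs give continuous paths of pairwise non-conjugate actions and of pairwise non-isotopic foliations. All members of these paths have vanishing first cohomology.

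Finally, $\mathrm{Diff}(Y)$ has only countably many components. So each diffeomorphism class meets the path of foliations in a countable set, and no member of the path is rigid even up to arbitrary diffeomorphisms. ∎
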